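\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm, right=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title{One invariant curve for each large period: \\ local rigidity of symplectic and outer billiard tables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Fix any integer $q_0$. We prove that a domain sufficiently close to an ellipse is an ellipse as soon as its symplectic billiard has, for every $q\ge q_0$, an invariant curve of points of period $q$. No symmetry is assumed, and the rotation numbers of the curves are arbitrary. The same holds for outer billiards. This gives, for both systems, a local Birkhoff--Poritsky theorem for integrable annuli in any position, and a polynomial lower bound for gaps in the area spectrum of non-elliptic tables. The statement is false at first order in the deformation. We treat all orders at once by a $p$-adic argument.
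\end{abstract}

\section{Introduction}
The symplectic billiard of P. Albers and S. Tabachnikov \cite{AT} and the outer billiard are the two twist maps attached to a convex planar domain by the area. Their periodic orbits are, respectively, the inscribed and the circumscribed polygons of critical area. Both commute with affine maps and both are integrable for ellipses. The Birkhoff--Poritsky conjecture for these systems asserts that no other table is integrable.

\medskip
Throughout, a \emph{table} is a bounded convex domain $\Omega$ whose boundary is at least $C^2$ and has positive curvature. Three boundary points $X,Y,Z$ are consecutive for the symplectic billiard if $Z-X$ is parallel to the tangent at $Y$. The outer billiard reflects an exterior point in the point of contact of one of its two tangents to $\Omega$, chosen according to the orientation.

\medskip
For symplectic billiards, L. Baracco and O. Bernardi \cite{BB} proved the conjecture when the whole phase space is foliated by invariant curves. With A. Nardi \cite{BBN1}, and following M. Bialy and A. Mironov \cite{BM}, they treated centrally symmetric tables foliated up to rotation number $1/4$. D. Tsodikovich \cite{Ts} proved that a table near an ellipse with invariant curves of periodic points of rotation number $1/q$ for \emph{all} $q\ge3$ is an ellipse. The orbits of rotation number $1/q$, $q\ge 3$, are also the source of the area spectral rigidity of axially symmetric tables near an ellipse, proved in \cite{BBN2} and \cite{FSV}. For outer billiards, the conjecture is known for totally foliated phase spaces \cite{Bi} and for polynomial first integrals \cite{GS}.

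The three perturbative results \cite{Ts,BBN2,FSV} rest on one count. The orbits of period $q$ control the $q$-th harmonic of the deformation, and affine maps take care of the harmonics of order at most two. But a table which is integrable only near its boundary, or on a thin annulus, provides invariant curves only for periods $q\ge q_0$, with $q_0$ large. The harmonics of order $3,\dots,q_0-1$ are then invisible to the linearized problem.

\medskip
For Birkhoff billiards, the local theorems using all $q\ge3$ are due to A. Avila, J. De Simoi and V. Kaloshin \cite{ADK} and to Kaloshin and A. Sorrentino \cite{KS}. Small periods were dispensed with by G. Huang, Kaloshin and Sorrentino \cite{HKS} for $q_0\le5$, and by I. Koval \cite{Ko} for every $q_0$ near almost every ellipse; see also \cite{Hu} for interior caustics near non-circular ellipses. The recent preprints \cite{OA} announce the global conjecture for Birkhoff billiards with a foliated neighbourhood of the boundary. In \cite{HKS,Ko} the missing harmonics are recovered because the eccentricity couples them to the others. In affine geometry every ellipse is a circle, so that, as observed in \cite[Section 1]{Ts}, this method is not available for symplectic billiards.

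\medskip
In this paper we solve the problem for symplectic and outer billiards and for every $q_0$. Our hypothesis is much weaker than the existence of a foliation: the rotation numbers are not prescribed, and they need not be dense in any interval.

\medskip
\noindent\textbf{DEFINITION.} A \emph{periodic curve of period $q$} is a homotopically non-trivial invariant curve all of whose points have minimal period $q$. A table is \emph{weakly $q_0$-integrable} if it has at least one periodic curve of period $q$ for every $q\ge q_0$.

\medskip
\noindent\textbf{THEOREM.} Consider either the symplectic or the outer billiard. For every $q_0\ge3$ there are an integer $r$ and a $C^r$ neighbourhood of the ellipses in which every weakly $q_0$-integrable table is an ellipse.

\medskip
The theorem covers tables with periodic curves of rotation number $1/q$ for all $q\ge q_0$. It covers tables foliated on an annulus, adjacent to the boundary or not (Corollary \ref{annulus}). It also has a quantitative form concerning the area spectrum (Theorem \ref{quant}) and a consequence far from ellipses (Corollary \ref{family}). We stress that $r$ and the neighbourhood depend on $q_0$, and that we do not compute them. The global conjecture remains open.

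\medskip
The proof has two parts. From a sequence of counterexamples tending to the circle we first extract a formal table $1+\sum_{n\ge3}c_ne^{inx}$ with only positive harmonics, which is still weakly integrable. This object is analogous to the semi-standard map of J. Greene and I. Percival \cite{GP}. Its integrability amounts to infinitely many polynomial equations in the $c_n$, of the kind studied for circular Birkhoff billiards by C. E. Koudjinan and R. Ram\'irez-Ros \cite{KR}. We then show that these equations have only the zero solution. Let $c_m$ be the first non-zero coefficient and let $p$ be a large prime. In a $p$-adic valuation, a rotation of order $mp$ is close to a rotation of order $m$, whatever its angle. Hence the curve of period $mp$ feels the resonance of period $m$ opened by $c_m$, and this prevents its action from being constant. The case $m=4$ of the symplectic billiard is exceptional and needs a short computation.

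Cyclotomic arithmetic was already used, for the linearized problem, by Koval \cite{Ko}. Our rescaling near a resonance is a $p$-adic version of one known for Lindstedt series \cite{BG}, and the final contradiction comes from a classical property of the Cartier operator \cite{Ca}.

\medskip
Section \ref{S2} contains the notation, the quantitative statement and its corollaries. In Section \ref{S3} we normalize the tables and reduce the statement to Theorem \ref{formal}, on formal power series. Section \ref{S4} collects the algebraic tools, and Theorem \ref{formal} is proved in Section \ref{S5}.

\section{Preliminaries and statement of the result}\label{S2}
Let the origin be inside $\Omega$. We describe $\Omega$ by a $2\pi$-periodic function $f$: the radial function for the symplectic billiard, and the support function for the outer billiard. In both cases an orbit is an increasing sequence of angles, and there is a generating function of the form
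\begin{equation}\label{L}
L(x,y)=A(y-x)f(x)f(y)+B(y-x)\big(f(y)-f(x)\big)^2 .
\end{equation}
\begin{itemize}
\item[$(S)$] For the symplectic billiard, $A(t)=\sin t$ and $B=0$. Thus $L(x,y)=\det(\gamma(x),\gamma(y))$, where $\gamma(x)=f(x)(\cos x,\sin x)$. The phase space is $x<y<x^*$, where $x^*$ is the next angle at which the tangent is parallel to $\gamma'(x)$; see \cite{AT}.
\item[$(O)$] For the outer billiard, $A(t)=\tan(t/2)$ and $B(t)=-\frac12\cot t$. The phase space is $x<y<x+\pi$, and $(x,y)$ stands for the intersection of the tangents with normal angles $x$ and $y$. If $l_1,l_2$ are the distances from this point to the two points of contact, differentiation gives
$$2\partial_1L=-l_1^2+(f'^2-f^2)(x),\qquad 2\partial_2L=l_2^2-(f'^2-f^2)(y).$$
\end{itemize}
In both cases $L$ is antisymmetric, $\partial_1\partial_2L\neq0$ on the phase space, and the image of $(x_-,x)$ is the only point $(x,x_+)$ of the phase space such that
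\begin{equation}\label{EL}
\mathcal E(x_-,x,x_+):=\partial_2L(x_-,x)+\partial_1L(x,x_+)=0 .
\end{equation}
The \emph{action} of an orbit of period $q$ is $\sum_{j=0}^{q-1}L(x_j,x_{j+1})$. It is twice the area of the polygon in case $(S)$ and its area in case $(O)$, counted with multiplicity. These numbers generate the area spectrum.

By Birkhoff's theorem, a homotopically non-trivial invariant curve is a graph $y=T(x)$, where $T$ is the lift of a circle homeomorphism. It is a periodic curve of period $q\ge3$ when $T^q(x)\equiv x+2\pi h$ for a reduced fraction $h/q\in(0,1/2)$, its rotation number.

\begin{definition}
We denote by $d_r(\Omega)$ the infimum of $\|f-1\|_{C^r}$ over the images of $\Omega$ under orientation preserving affine maps.
\end{definition}

Increasing $q_0$ only weakens the hypothesis of the Theorem. We therefore fix $q_0\ge12$, and we use only the periods in
$$\QQ:=\{q\ge q_0:\ q=kp\text{ with $p$ prime and }1\le k\le q_0\}.$$
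This set has density zero. However, \emph{every $n\ge q_0$ has a divisor in $\QQ$}, namely its smallest divisor which is at least $q_0$. The Theorem of the Introduction is contained in the following one.

\begin{theorem}\label{quant}
There exist $r,M\in\mathbb N$ and $\delta_0>0$, depending only on $q_0$, with the following property. If $\Omega$ is not an ellipse and $d_r(\Omega)<\delta_0$, there is $q\in\QQ$, $q\le1/d_0(\Omega)$, such that for every reduced fraction $h/q\in(0,1/2)$:
\begin{itemize}
\item[$(i)$] there is no periodic curve of rotation number $h/q$;
\item[$(ii)$] there are two orbits of period $q$ and rotation number $h/q$ whose actions differ by at least $\mathrm{Area}(\Omega)\,d_0(\Omega)^M$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{annulus}
For every $l>0$ there are $r$ and $\delta_0>0$ such that the following holds. If $d_r(\Omega)<\delta_0$ and some annulus of the phase space is continuously foliated by homotopically non-trivial invariant curves whose rotation numbers cover an interval of length $l$, then $\Omega$ is an ellipse.
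\end{corollary}
\begin{proof}
The leaves are graphs of maps $T_s$, continuous and strictly increasing in $s$. Let $h/q$ be interior to the interval. For each $x$ there is a unique $s(x)$ with $T_{s(x)}^q(x)=x+2\pi h$. The function $s(x)$ is continuous, and constant along the resulting periodic orbits. Hence the graph of $x\mapsto T_{s(x)}(x)$ is a periodic curve. By inclusion--exclusion, the interval contains $l\varphi(q)+O(\sqrt q)$ reduced fractions with denominator $q$, where $\varphi$ is Euler's function. This number is positive for $q\ge q_0(l)$.
\end{proof}

\begin{corollary}\label{family}
Let $(\Omega_s)_{|s|<1}$ be a real analytic family of real analytic tables. Suppose that $\Omega_0$ is an ellipse and that some $\Omega_s$ is not. Then, for all but countably many $s$, the table $\Omega_s$ is not weakly $q_0$-integrable for any $q_0$.
\end{corollary}
\begin{proof}
By a theorem of C. Fierobe and Sorrentino \cite{FS}, for each $h/q$ the set of $s$ for which $\Omega_s$ has a periodic curve of rotation number $h/q$ is either discrete or the whole interval. Suppose that for every large $q$ the second case occurs for some $h$. By the Theorem, $\Omega_s$ has constant affine curvature for small $s$, hence for all $s$, which is excluded. So for infinitely many $q$ all these sets are discrete, and it suffices to take $s$ outside their union.
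\end{proof}

\section{Normalization and one-sided deformation series}\label{S3}
We write $\hat w_n$ for the Fourier coefficients of a function $w$, and $\Pi_jw=\sum_{|n|\ge j}\hat w_ne^{in\theta}$.

\begin{lemma}\label{norm}
Let $r\ge2$. If $d_{r+1}(\Omega)$ is small, an affine image of $\Omega$ has $f=1+g$ with $\hat g_n=0$ for $|n|\le2$. Moreover $\|g\|_{C^r}\to0$ as $d_{r+1}(\Omega)\to0$.
\end{lemma}
\begin{proof}
Use the maps $z\mapsto z+Sz+v$, with $S$ a symmetric matrix. At the unit circle, the first variation of both the radial and the support function is $\langle S\mathbf e+v,\mathbf e\rangle$, where $\mathbf e=(\cos x,\sin x)$. This is an isomorphism from the pairs $(S,v)$ to the real trigonometric polynomials of degree at most two. The implicit function theorem concludes the proof.
\end{proof}

Suppose that Theorem \ref{quant} is false. Apply its negation with $r=\nu+1$, $M=\nu$ and $\delta_0$ very small, and normalize. For each large $\nu$ we obtain a table with $f=1+g$, where
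$$0<\|g\|_{C^\nu}\le e^{-\nu},\qquad \hat g_n=0\quad\text{for }|n|\le2 .$$
We omit the index $\nu$ and put
$$\delta=\|g\|_{C^0},\qquad Q=\delta^{-1/\sqrt\nu}.$$
Then $Q\to\infty$ and $Q\le1/\delta\le1/d_0(\Omega)$. For every $q\in\QQ$ with $q\le Q$ we choose a fraction $h/q$ for which $(i)$ or $(ii)$ fails, and we set $t=2\pi h/q$.

Let $w$ be a function, or a number, depending on $\nu$ and possibly on $q$. We write $w\preceq Y$ if, for every $s\in\mathbb N$ and $\alpha>0$,
$$\|w\|_{C^s}\le\delta^{-\alpha}Y\qquad\text{for all large $\nu$, uniformly in }q\le Q .$$
We call $w$ \emph{negligible} if $w\preceq\delta^N$ for every $N$. Every fixed power of $Q$ is $\preceq1$. Since $|\hat g_n|\le|n|^{-\nu}$, the tail $\Pi_Qg$ is negligible. Since also $|\hat g_n|\le\delta$, we get $g\preceq\delta$.

\begin{lemma}\label{param}
For each $q\in\QQ$ with $q\le Q$ there is a $2\pi$-periodic function $u\preceq\delta$ such that $\hat u_n=0$ for $q\mid n$, and
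$$\mathcal E[u](\theta):=\mathcal E\big(\theta-t+u(\theta-t),\ \theta+u(\theta),\ \theta+t+u(\theta+t)\big)$$
is negligible.
\end{lemma}
\begin{proof}
The interval $I=[1/q,\pi-1/q]$ contains the $2/q$-neighbourhood of $t$. On $I$ the functions $A$, $B$, $1/A$ and $1/A''$ are $\preceq1$. For large $\nu$, the pairs with $y-x\in I$ lie in the phase space. If both steps are in $I$, then
\begin{equation}\label{near}
\mathcal E(x_-,x,x_+)-\big[A'(x-x_-)-A'(x_+-x)\big]\preceq\delta .
\end{equation}

Consider configurations $x_j=\theta+jt+y_j$, where $(y_j)$ is $q$-periodic with zero sum. We require that the $q$ numbers $\mathcal E(x_{j-1},x_j,x_{j+1})$ be equal. For $g=0$ this system does not depend on $\theta$ and is solved by $y=0$. Its linearization is $-A''(t)$ times the discrete Laplacian, whose inverse on sequences with zero sum has norm $\preceq1$. By \eqref{near} and the contraction principle, there is a unique solution $y(\theta)$ with $\max|y_j|\le\sqrt\delta$, and implicit differentiation gives $y\preceq\delta$. By uniqueness, $y_j(\theta)=u(\theta+jt)$, where $u=y_0$ is $2\pi$-periodic. The zero sum condition means that $\hat u_n=0$ for $q\mid n$.

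The action $W(\theta)$ of this configuration satisfies $W\preceq1$ and $W'=q\,\mathcal E[u]$. In particular, its maximum and minimum are actions of periodic orbits. If $(ii)$ fails, the oscillation of $W$ is at most $4\delta^\nu$, and $W'$ is negligible by interpolation.

If $(i)$ fails, let $y=T(x)$ be the periodic curve. By \eqref{near} and the intermediate value theorem, a step of an orbit lying within $3/(2q)$ of $t$ differs from the following step by $\preceq\delta$. Suppose that $|T(x)-x-t|\le1/q$. The $q$ steps of the orbit of $x$ then differ from one another by $\preceq\delta$. Their mean is $t$, so they are within some $\delta_1\preceq\delta$ of $t$, with $\delta_1$ independent of $x$. The continuous function $T(x)-x-t$ vanishes somewhere, and $\delta_1<1/q$. Hence it is bounded by $\delta_1$ everywhere. Every orbit on the curve is therefore one of the configurations found above, with $\theta=\frac1q\sum_{j=0}^{q-1}(T^j(x)-jt)$. This $\theta$ takes all real values, so $\mathcal E[u]\equiv0$.
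\end{proof}

Write $w_\pm(\theta)=w(\theta\pm t)$. By Taylor's formula,
\begin{equation}\label{taylor}
\mathcal E[u]=-A''(t)(u_++u_--2u)-A'(t)(g_+-g_-)+2A(t)g'+\mathcal N .
\end{equation}
For each fixed $k$, the function $\mathcal N$ is the sum of a remainder $\preceq\delta^{k+1}$ and of finitely many monomials of degrees $2,\dots,k$ in $u$, $u_\pm$, $g$, $g_\pm$ and their derivatives, with constant coefficients $\preceq1$. Up to the Fourier coefficients of a negligible function, we thus have
\begin{equation}\label{fourier}
2A''(t)(1-\cos nt)\,\hat u_n+2i\big(nA(t)-A'(t)\sin nt\big)\hat g_n=-\hat{\mathcal N}_n .
\end{equation}
For $q_0\le|n|\le Q$, choose $q\in\QQ$ dividing $n$. The left-hand side becomes $2inA(t)\hat g_n$, and we obtain $\Pi_{q_0}g\preceq\delta^2$. Consequently the number
$$\varepsilon:=\max_{3\le n<q_0}|\hat g_n|^{1/n}$$
satisfies $\varepsilon^{q_0}\le\delta\le4q_0\varepsilon^3$ for large $\nu$. In particular, $\delta^{-\alpha}$ may be replaced by $\varepsilon^{-\alpha}$ in the definition of $\preceq$.

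\begin{lemma}\label{graded}
For every fixed $j\ge1$ we have $\Pi_jg\preceq\varepsilon^j$ and $\Pi_ju\preceq\varepsilon^j$.
\end{lemma}
\begin{proof}
Let $\GG_k$ be the class of $w\preceq\varepsilon$ such that $\Pi_jw\preceq\varepsilon^j$ for $1\le j\le k$. It is stable under derivatives and shifts. Moreover $\GG_k\GG_k\subset\GG_{k+1}$. Indeed, split each factor into its harmonics of order less than $k$ and its tail. A product involving a tail is $\preceq\varepsilon^{k+1}$. The product of the harmonics $n$ and $n'$ has frequency $n+n'$ and is $\preceq\varepsilon^{|n|+|n'|}$.

We have $g,u\in\GG_1$. If $g,u\in\GG_k$, then $\mathcal N\in\GG_{k+1}$. Let $|n|\ge k+1$. If $|n|<q_0$, then $|\hat g_n|\le\varepsilon^{k+1}$ by definition. If $q_0\le|n|\le Q$, then \eqref{fourier}, for a period dividing $n$, gives $\hat g_n\preceq\varepsilon^{k+1}$ uniformly in $n$. Since $\Pi_Qg$ is negligible, $g\in\GG_{k+1}$. Finally, $1-\cos nt\ge q^{-2}$ for $q\nmid n$, so \eqref{fourier} gives $u\in\GG_{k+1}$.
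\end{proof}

We now describe the limit object. Put $\xi=e^{ix}$ and $\tau=e^{i(y-x)}$, and write $A(y-x)=a(\tau)$ and $B(y-x)=b(\tau)$. For a function of one variable $z$, let $D=z\,d/dz$, and set $a_1=Da$, $a_2=D^2a$. Explicitly,
\begin{equation}\label{table}
\begin{array}{lllll}
(S)& a=\dfrac{\tau-\tau^{-1}}{2i},& a_1=\dfrac{\tau+\tau^{-1}}{2i},& a_2=a,& b=0;\\[3mm]
(O)& a=\dfrac{\tau-1}{i(\tau+1)},& a_1=\dfrac{2\tau}{i(\tau+1)^2},& a_2=\dfrac{2\tau(1-\tau)}{i(\tau+1)^3},& b=\dfrac{\tau^2+1}{2i(\tau^2-1)}.
\end{array}
\end{equation}
Let $\K\supset\mathbb C$ be a field. A \emph{formal table} is a series $f(\xi)=1+\sum_{n\ge3}c_n\xi^n$ with $c_n\in\K$. Its generating function is
$$\mathcal L(\xi,\tau)=a(\tau)f(\xi)f(\tau\xi)+b(\tau)\big(f(\tau\xi)-f(\xi)\big)^2 .$$
Up to a factor $i$, the derivatives $\partial_1$ and $\partial_2$ become $D_1=\xi\partial_\xi-\tau\partial_\tau$ and $D_2=\tau\partial_\tau$. The involution $(\xi,\tau)\mapsto(\tau\xi,1/\tau)$ exchanges them and changes the sign of $\mathcal L$. We put $P=D_1\mathcal L$. For $\rho\neq0,\pm1$ and a series
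$$K(\zeta)=\zeta\kappa(\zeta),\qquad\kappa=1+\sum_{n\ge1}\kappa_n\zeta^n\in\K[[\zeta]],$$
we define the power series
\begin{equation}\label{defE}
\tau_\pm=\frac{K(\rho^{\pm1}\zeta)}{K(\zeta)},\qquad E=P(K,\tau_+)-P(K,\tau_-),\qquad\ell=\mathcal L(K,\tau_+).
\end{equation}
By antisymmetry, $E=0$ is equation \eqref{EL} for the three points $K(\zeta/\rho)$, $K(\zeta)$, $K(\rho\zeta)$.

\begin{definition}
A \emph{formal curve of period $q\ge3$} is a pair $(\rho,K)$, with $\rho$ a root of unity of order $q$, such that $E=0$.
\end{definition}

\begin{proposition}\label{limit}
If Theorem \ref{quant} is false, there is a formal table $f\neq1$, over some field $\K\supset\mathbb C$, with a formal curve of every period $q\in\QQ$.
\end{proposition}
\begin{proof}
We use a field of asymptotic numbers in the manner of \cite{LR}. Fix a non-principal ultrafilter on the indices $\nu$; ``almost all'' refers to it. Consider the ring of complex sequences $(z_\nu)$ such that, for every $\alpha>0$, $|z_\nu|\le\varepsilon^{-\alpha}$ for almost all $\nu$. Those which satisfy $|z_\nu|\le\varepsilon^\alpha$ for some $\alpha>0$ and almost all $\nu$ form an ideal. Every other element is invertible modulo this ideal. So the quotient is a field $\K$, and it contains $\mathbb C$.

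Fix $q\in\QQ$. The number $\rho=e^{it}$ is the same for almost all $\nu$. To $w\in\bigcap_k\GG_k$ we associate
$$w^\sharp=\sum_{n\ge1}\big[\hat w_n/\varepsilon^n\big]\zeta^n\in\K[[\zeta]].$$
This map is additive. It turns the shift by $t$ into $\zeta\mapsto\rho\zeta$, and $d/d\theta$ into $iD$. It is also multiplicative, because in the coefficient $\sum_j\hat v_j\hat w_{n-j}$ of a product $vw$ the terms with $j\le0$ or $j\ge n$ contribute $\preceq\varepsilon^{n+1}$. Finally, $w\preceq\varepsilon^{k+1}$ implies $w^\sharp\equiv0$ modulo $\zeta^{k+1}$.

By Lemma \ref{graded} we may put $f=1+g^\sharp$ and $K=\zeta\exp(iu^\sharp)$. The Taylor expansion of $iE$ in terms of $g^\sharp$ and $u^\sharp$ is the image of \eqref{taylor} under $\sharp$. Since $\mathcal E[u]$ is negligible, $E\equiv0$ modulo every power of $\zeta$. Lastly, there is $n<q_0$ with $|\hat g_n|=\varepsilon^n$ for almost all $\nu$, so $f\ne1$.
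\end{proof}

Theorem \ref{quant} is therefore a consequence of the following algebraic statement.

\begin{theorem}\label{formal}
A formal table with a formal curve of every period $q\in\QQ$ is equal to $1$.
\end{theorem}

\section{Preliminary results on formal curves and valuations}\label{S4}
From now on $f$ satisfies the hypothesis of Theorem \ref{formal}. We may assume that $\K$ is algebraically closed. Let $E_n$ and $\ell_n$ be the coefficients of $E$ and $\ell$. Expanding \eqref{defE} gives $E_0=0$ and
\begin{equation}\label{rec}
\begin{split}
E_n&=N_n-\mu_n\kappa_n,\qquad \mu_n=a_2(\rho)\,\rho^{-n}(\rho^n-1)^2,\\
N_n&=\big[2n\,a(\rho)-a_1(\rho)(\rho^n-\rho^{-n})\big]c_n+R_n .
\end{split}
\end{equation}
Here $R_n$ is a polynomial in the $c_j$ and $\kappa_j$ with $j<n$. Its coefficients lie in $\mathbb Z[i,\frac12,\rho^{\pm1},(\rho^2-1)^{-1}]$, and it is homogeneous of weight $n$ when $c_j$ and $\kappa_j$ have weight $j$. In particular, the equations are invariant under the \emph{rescaling}
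\begin{equation}\label{scale}
c_n\mapsto\lambda^nc_n,\qquad\kappa_n\mapsto\lambda^n\kappa_n\qquad(\lambda\ne0).
\end{equation}
Note that $N_n$ is the $n$-th coefficient of $E$ when $\kappa$ is truncated below degree $n$.

\begin{lemma}\label{basic}
Let $\rho$ have order $q\ge3$, and let $m$ be a positive multiple of $q$.
\begin{itemize}
\item[$(a)$] If there is a formal curve $(\rho,K)$, there is one with $\kappa_n=0$ for all positive multiples $n$ of $q$. We call it \emph{normalized}.
\item[$(b)$] Under a variation $V(\zeta)$ of $\log K$, the first variation of $\ell_m$ is the coefficient of $\zeta^m$ in $EV$.
\item[$(c)$] If $E_n=0$ for all $n\le m$, then $\ell_m=0$.
\end{itemize}
\end{lemma}
\begin{proof}
$(a)$ If $\phi(0)=1$, the substitution $\zeta\mapsto\zeta\phi(\zeta^q)$ commutes with multiplication by $\rho$, so it preserves formal curves. Choose the coefficients of $\phi$ successively.

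$(b)$ The variation of $\ell$ is $D_1\mathcal L(K,\tau_+)V(\zeta)+D_2\mathcal L(K,\tau_+)V(\rho\zeta)$. Replacing $\zeta$ by $\zeta/\rho$ in the second term does not change its $m$-th coefficient, and turns the sum into $EV$.

$(c)$ The variation $V=DK/K$ produces $D\ell$, whose $m$-th coefficient is $m\ell_m$.
\end{proof}

For an odd prime $p$, a \emph{$p$-adic ring} will mean a valuation ring $\OO$ of $\K$ whose maximal ideal $\mm$ contains $p$.

\begin{lemma}\label{exist}
Given a finite subset of $\K$, for every sufficiently large prime $p$ there is a $p$-adic ring containing it.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the ring generated by the subset. By the Nullstellensatz, $\Lambda$ has a homomorphism to a number field. Its image is integral over $\mathbb Z[1/N]$ for some $N$. Hence a prime $p\nmid N$ is not invertible in $\Lambda$, and lies in a prime ideal $\mathfrak p$. By Chevalley's extension theorem \cite[Theorem 10.2]{Ma}, there is a valuation ring $\OO\supset\Lambda$ of $\K$ with $\mm\cap\Lambda=\mathfrak p$.
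\end{proof}

A $p$-adic ring is integrally closed, so it contains all roots of unity. If $\omega\ne1$ has order prime to $p$, then $\omega-1$ is a unit. If $\eta$ has order $p$, then $\varpi=\eta-1$ belongs to $\mm$ and
\begin{equation}\label{eta}
\eta^n\equiv1+n\varpi\pmod{\varpi^2}\qquad\text{for all }n\in\mathbb Z .
\end{equation}
In particular, $\eta^n-1$ is $\varpi$ times a unit when $p\nmid n$.

\begin{lemma}\label{integral}
Let $p\ge q_0$ be prime. A $p$-adic ring $\OO$ which contains $c_n$ for $n<q_0$ contains all the $c_n$.
\end{lemma}
\begin{proof}
Let $n\ge q_0$, and assume that $c_j\in\OO$ for $j<n$.

Suppose first that $p\nmid n$. Take a normalized formal curve whose period $q\in\QQ$ divides $n$. By \eqref{table}, the numbers $\rho^2-1$, $a(\rho)$, and $\mu_j$ for $q\nmid j$, are units. Thus \eqref{rec} gives successively $\kappa_j\in\OO$ for $j<n$. Then $E_n=0$ reads $2na(\rho)c_n=-R_n\in\OO$, so $c_n\in\OO$.

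Suppose now that $p\mid n$. Take a normalized formal curve of period $p$, and put $\varpi=\rho-1$. We claim that, for this $\rho$ and for \emph{any} $f$ and $\kappa$ with coefficients in $\OO$,
\begin{equation}\label{laz}
\ell\in\varpi\,\OO[[\zeta]],\qquad E\in\varpi^3\OO[[\zeta]].
\end{equation}
Indeed, $\tau-1$ divides $f(\tau\xi)-f(\xi)$. So the coefficients of $\mathcal L$, as a series in $\xi$, are multiples of $\tau-1$ in $\OO[\tau^{\pm1},(1+\tau)^{-1}]$. By antisymmetry, $D_2P=D_1D_2\mathcal L$ vanishes at $\tau=1$. Therefore
$$P(\xi,\tau)=P(\xi,1)+(\tau-1)^2G(\xi,\tau),$$
where $G$ has coefficients in the same ring. By \eqref{eta}, $\tau_\pm-1\equiv\pm\varpi\,DK/K$ modulo $\varpi^2$, and \eqref{laz} follows.

For $p\nmid j$, the number $\mu_j$ is $\varpi^3$ times a unit. Applying \eqref{laz} to truncations of $f$ and $\kappa$, we get successively $\kappa_j\in\OO$ for $j<n$. Since $\kappa_n=0$, it follows that $\ell_n\in2a(\rho)c_n+\varpi\OO$. But $\ell_n=0$ by Lemma \ref{basic}$(c)$, and $a(\rho)$ is $\varpi$ times a unit. Hence $c_n\in\OO$.
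\end{proof}

The last tool is the fact that logarithmic differentials are fixed by the Cartier operator \cite{Ca}.

\begin{lemma}\label{cartier}
Let $F$ be a power series with $F(0)=1$ over a field of characteristic $p$, and write $DF/F=\sum_{n\ge1} s_n\zeta^n$. Then $s_{pn}=s_n^p$.
\end{lemma}
\begin{proof}
Write $F=\prod_{j\ge1}(1-z_j\zeta^j)$. Then $s_n=-\sum_{j\mid n}jz_j^{n/j}$. The terms with $p\mid j$ vanish, the divisors prime to $p$ of $n$ and of $pn$ are the same, and $j^p=j$.
\end{proof}

\section{Proof of Theorem \ref{formal}}\label{S5}
We first show that the curves of large period force the vanishing of obstructions at small periods.

Let $3\le q\le q_0$, let $k\ge1$ be prime to $q$, and put $m=kq$. Assume that
\begin{equation}\label{lac}
c_n=0\qquad\text{whenever }n<m\text{ and }k\nmid n .
\end{equation}
This is no restriction when $k=1$. The only other case we need is $k=4$, $q=3$. Regard $\rho$ as a variable, and solve $E_n=0$ for $n<m$ by \eqref{rec}. We find $\kappa_n=0$ for $k\nmid n$. The remaining $\kappa_n$, and the \emph{obstruction} $N_m=N_m(\rho)$, are polynomials in $c_3,\dots,c_m$ with coefficients in the ring
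\begin{equation}\label{ring}
\mathbb Z\Big[i,\ \tfrac12,\ \rho^{\pm1},\ (\rho^2-1)^{-1},\ (\rho^{jk}-1)^{-1}:\ 0<j<q\Big].
\end{equation}
In particular, they are defined at the primitive $q$-th roots of unity.

\begin{proposition}\label{key}
Assume \eqref{lac} and, in case $(S)$, that $q\neq4$. Then $N_m(\omega)=0$ for some primitive $q$-th root of unity $\omega$.
\end{proposition}
\begin{proof}
Suppose not. By Lemmas \ref{exist} and \ref{integral}, there are a prime $p>\max(q_0,m)$ and a $p$-adic ring $\OO$ which contains all the $c_n$ and in which all the numbers $N_m(\omega)$ are units. Take a normalized formal curve $(\rho,K)$ of period $pq\in\QQ$. Write $\rho=\omega\eta$, with $\omega$ of order $q$ and $\eta$ of order $p$, and put $\varpi=\eta-1$.

Since $\rho\equiv\omega$ modulo $\mm$, it follows from \eqref{ring} that $N_m(\rho)$ is a unit. By \eqref{table}, so are $\rho^2-1$, $a_2(\rho)$ and $a_1(\rho)$. The last fact is where we use $q\ne4$ in case $(S)$. Consequently,
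\begin{equation}\label{mu}
\mu_n\text{ is a unit if }q\nmid n,\qquad\mu_n/\varpi^2\text{ is a unit if }q\mid n\text{ and }p\nmid n .
\end{equation}
As $m<p$, the coefficients $\kappa_n$ with $n<m$ are those computed above, and they lie in $\OO$. Moreover $\varpi^2\kappa_m$ is a unit. Choose $\lambda\in\mm$ with $\lambda^m=\varpi^2$ and apply the rescaling \eqref{scale}, keeping the same notation. Now
\begin{equation}\label{start}
c_n\in\lambda^n\OO\ \text{ for all }n,\qquad\kappa_n\in\mm\ \text{ for }0<n<m,\qquad\kappa_m\text{ is a unit.}
\end{equation}

\smallskip
\noindent\emph{Step 1: a ring adapted to the resonance.} For $n\ge0$, let $j(n)$ be the least positive multiple of $k$ congruent to $n$ modulo $q$. Then $j(n)\le m$, with equality exactly when $q\mid n$, and $j(n+n')\le j(n)+j(n')$. Put
$$\II=\Big\{\sum_{n\ge0}z_n\zeta^n:\ z_n\in\lambda^{j(n)}\OO\Big\},\qquad\RR=\OO[[\zeta^q]]+\II .$$
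Then $\RR$ is a ring, and $\II$ is an ideal of $\RR$ containing $\varpi^2\OO[[\zeta]]$. Both are closed for the $\zeta$-adic topology and stable under $\zeta\mapsto\rho^{\pm1}\zeta$. An element of $\RR$ whose constant term is a unit is invertible in $\RR$. By \eqref{lac} and \eqref{start}, $c_n\zeta^n\in\II$ for every $n$.

Let $\kappa$ be \emph{any} element of $\RR$ with constant term $1$. Let $F\in\OO[[\zeta^q]]$ be the sum of its terms of degree divisible by $q$, so that $\kappa\equiv F$ modulo $\II$. We claim that
\begin{equation}\label{cong}
E\equiv0,\qquad\ell\equiv a(\rho)+\varpi\,a_1(\rho)\frac{DF}{F}\pmod\II .
\end{equation}
The series $f-1$ and $Df$, evaluated at $K(\zeta)$ or at $K(\rho^{\pm1}\zeta)$, belong to $\II$. The functions $a$, $b$, $Da$, $Db$, evaluated at $\tau_\pm$, belong to $\RR$. Hence
$$E\equiv a_1(\tau_-)-a_1(\tau_+),\qquad\ell\equiv a(\tau_+)\pmod\II .$$
By \eqref{eta}, $F(\rho^{\pm1}\zeta)=F(\eta^{\pm1}\zeta)\equiv F\pm\varpi DF$ modulo $\varpi^2$. So, modulo $\II$,
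$$\tau_\pm\equiv\rho^{\pm1}\Big(1\pm\varpi\frac{DF}F\Big),\qquad\tau_+\tau_-\equiv1 .$$
Since $a_1(1/\tau)=a_1(\tau)$, this proves \eqref{cong}.

\smallskip
\noindent\emph{Step 2: the formal curve lies in $\RR$.} Suppose that the truncation of our $\kappa$ below degree $n$ belongs to $\RR$. By \eqref{cong}, $\mu_n\kappa_n=N_n\in\lambda^{j(n)}\OO$. We use \eqref{mu}. If $q\nmid n$, then $\kappa_n\in\lambda^{j(n)}\OO$. If $q\mid n$ and $p\nmid n$, then $\lambda^{j(n)}=\varpi^2$, so $\kappa_n\in\OO$. If $pq\mid n$, then $\kappa_n=0$ by normalization. By induction, $\kappa\in\RR$.

\smallskip
\noindent\emph{Step 3: the action is not constant.} Write $DF/F=\sum s_n\zeta^n$ for our formal curve. By \eqref{start}, $s_m\equiv m\kappa_m\not\equiv0$ modulo $\mm$. Lemma \ref{cartier}, applied over $\OO/\mm$, shows that $s_{pm}$ is a unit. On the other hand, $pm$ is a multiple of the period $pq$, so $\ell_{pm}=0$ by Lemma \ref{basic}$(c)$. Then \eqref{cong} gives $\varpi\,a_1(\rho)s_{pm}\in\varpi^2\OO$, that is, $s_{pm}\in\varpi\OO$. This is a contradiction.
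\end{proof}

The following computation will deal with the exceptional period.

\begin{lemma}\label{four}
In case $(S)$, suppose that $c_4=1$.
\begin{itemize}
\item[$(a)$] If $\log f=\xi^4+\varphi_2\xi^8+O(\xi^9)$ and $N_8(\omega)=0$ for some $\omega$ of order $8$, then $\varphi_2=4$.
\item[$(b)$] Let $\log f=\xi^4+4\xi^8+\varphi_3\xi^{12}+O(\xi^{13})$ and $N_{12}(\omega)=0$. If $\omega$ has order $12$, then $\varphi_3=26$. If $\omega$ has order $3$, then $\varphi_3=82/3$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $m=8$ or $m=12$, and put $\sigma=\omega^4$, $S=(\omega+\omega^{-1})^2$ and $X=\zeta^4$. By hypothesis there is a polynomial $\kappa$ in $X$ with $E_n=0$ for all $n\le m$, so $\ell_m=0$. The equation $E_4=0$ gives
$$v:=\kappa_4=\frac{8-S(S-2)}{S(S-4)}=-\frac{S+2}S .$$
Since $E_0=E_4=0$, Lemma \ref{basic}$(b)$ shows that $\ell_m$ does not depend on the coefficients of $X^2$ and $X^3$ in $\log\kappa$. We may thus compute it with $K=\zeta e^{vX}$. Up to order $m$ in $\zeta$,
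$$\log f(K)=X+\psi_2X^2+\psi_3X^3,\qquad\psi_2=4v+\varphi_2,\qquad\psi_3=8v^2+8v\varphi_2+\varphi_3,$$
and
$$\frac{\ell}{a(\omega)}=e^{\Phi}\Big(\cosh\Psi+\frac{\omega+\omega^{-1}}{\omega-\omega^{-1}}\sinh\Psi\Big),$$
where
$$\Phi=(1+\sigma)X+(1+\sigma^2)\psi_2X^2+(1+\sigma^3)\psi_3X^3,\qquad\Psi=(\sigma-1)vX .$$

$(a)$ Here $\sigma=-1$, $S=2$ and $v=-2$. The coefficient of $X^2$ is $2\psi_2+2v^2=2\varphi_2-8$.

$(b)$ Here $\sigma$ has order $3$. Put $Y=\sigma^2X$. Then $\Phi=-Y-\psi_2Y^2+2\psi_3Y^3$ and $\Psi=(\sigma^2-\sigma)vY$. Moreover
$$(\sigma^2-\sigma)^2=-3,\qquad C:=(\sigma^2-\sigma)\frac{\omega+\omega^{-1}}{\omega-\omega^{-1}}=S(2-S).$$
Up to order three in $Y$, the series $\ell/a(\omega)$ is therefore
$$\Big(1-Y+(\tfrac12-\psi_2)Y^2+(2\psi_3+\psi_2-\tfrac16)Y^3\Big)\Big(1+CvY-\tfrac32v^2Y^2-\tfrac12Cv^3Y^3\Big),$$
and $\ell_{12}=0$ reads
$$2\psi_3+\psi_2-\tfrac16+(\tfrac12-\psi_2)Cv+\tfrac32v^2-\tfrac12Cv^3=0 .$$
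The two cases are as follows.
$$\begin{array}{c|cccccc}
\text{order of }\omega&S&v&C&\psi_2&\psi_3&\varphi_3\\\hline
12&3&-5/3&-3&-8/3&-46/9&26\\
3&1&-3&1&-8&10/3&82/3
\end{array}$$
The last column is the statement.
\end{proof}

\subsection{Conclusion of the proof}
Suppose that $f\ne1$, and let $c_m$ be its first non-zero coefficient, $m\ge3$. By \eqref{rec}, a normalized formal curve has $\kappa_n=0$ for $0<n<m$, and
\begin{equation}\label{first}
N_m(\omega)=2m\,a(\omega)c_m\neq0\qquad\text{whenever }\omega^m=1,\ \omega\neq\pm1 .
\end{equation}
If $m\ge q_0$, this contradicts the existence of a formal curve whose period divides $m$. So $m<q_0$. Then \eqref{first} contradicts Proposition \ref{key} with $k=1$ and $q=m$, unless we are in case $(S)$ and $m=4$. This completes the proof for outer billiards.

In the remaining case, rescale so that $c_4=1$. Recall that $q_0\ge12$. We apply Proposition \ref{key} with $k=1$ successively for $q=5,6,7,9,10,11$. Each time, the non-zero $c_j$ and $\kappa_j$ with $j<q$ have index divisible by $4$. Hence $R_q=0$ by homogeneity, and $c_q=0$. Thus
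$$\log f=\xi^4+\varphi_2\xi^8+\varphi_3\xi^{12}+O(\xi^{13}).$$
We now combine Proposition \ref{key} with Lemma \ref{four} three times. The choice $(k,q)=(1,8)$ gives $\varphi_2=4$. The choice $(1,12)$ then gives $\varphi_3=26$, while the choice $(4,3)$ gives $\varphi_3=82/3$. This contradiction proves Theorem \ref{formal}. By Proposition \ref{limit}, Theorem \ref{quant} and the Theorem of the Introduction follow. \qed

\end{document}
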